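\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{observation}{Observation}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\wh}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Nearly optimal bounds in the idempotent theorem]{Nearly optimal bounds in Cohen's idempotent theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite Abelian group. We prove that a function $f:G\to\Z$ with $\|f\|_{A(G)}\leq M$ is a signed sum of at most $\exp(M^{2+o(1)})$ indicator functions of cosets, and that $\exp(M^{1+o(1)})$ cosets suffice when $f$ is the indicator function of a set. The second exponent is best possible. It follows that $\|1_A\|_{A(\Z/p\Z)}\geq (\log|A|)^{1-o(1)}$ whenever $p$ is prime and $|A|\leq p/2$.
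\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Cohen's idempotent theorem \cite{coh} says that an integer-valued Fourier--Stieltjes transform is a finite signed sum of indicator functions of cosets. We are concerned with the number of cosets needed, and we begin with enough notation to state the results.

Throughout, $G$ is a finite Abelian group, $\wh{G}$ is its dual (written additively), and $m_S$ is the uniform probability measure on a non-empty set $S\subset G$. For $f:G\to\C$ put
\[
\wh{f}(\gamma):=\int f\overline{\gamma}\,dm_G \quad\text{and}\quad \|f\|_{A(G)}:=\sum_{\gamma\in\wh{G}}|\wh{f}(\gamma)|.
\]
Let $\mathcal{W}(G)$ be the collection of all cosets of all subgroups of $G$. Each $W\in\mathcal{W}(G)$ has $\|1_W\|_{A(G)}=1$, so a signed sum of $L$ such functions has norm at most $L$. We prove two results in the other direction.

\begin{theorem}\label{thm.int}
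Suppose that $M\geq 1$ and $f:G\to\Z$ has $\|f\|_{A(G)}\leq M$. Then there is $z:\mathcal{W}(G)\to\Z$ with
\[
f=\sum_{W\in\mathcal{W}(G)}z(W)1_W \quad\text{and}\quad \|z\|_{\ell_1(\mathcal{W}(G))}\leq\exp\left(O(M^2\log^{O(1)}2M)\right).
\]
\end{theorem}

\begin{theorem}\label{thm.set}
Suppose that $M\geq 1$ and $A\subset G$ has $\|1_A\|_{A(G)}\leq M$. Then there is $z:\mathcal{W}(G)\to\Z$ with
\[
1_A=\sum_{W\in\mathcal{W}(G)}z(W)1_W \quad\text{and}\quad \|z\|_{\ell_1(\mathcal{W}(G))}\leq\exp\left(O(M\log^{O(1)}2M)\right).
\]
\end{theorem}

The first bound of this kind was $\exp(\exp(O(M^4)))$, due to Green and Sanders \cite{gs}, and Sanders \cite[Theorem 1.1]{san20} reduced it to $\exp(M^{4+o(1)})$. The best previous bound we know of, for sets as well as for integer-valued functions, is $\exp(O(M^4))$. This is due to Carenini \cite{car}, building on work of Beke, Goh, Hatami, Jaffe and Naylor \cite{bghjn}, and it holds in non-Abelian groups too.

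Arithmetic progressions in groups of prime order can require $\Omega(\exp(\pi^2M/4))$ cosets \cite[Proposition 1.2]{san20}. Theorem \ref{thm.set} is therefore sharp up to the power of $\log 2M$.

\subsection{Applications and connections}

Konyagin \cite{kon} and McGehee, Pigno and Smith \cite{mps} proved Littlewood's conjecture that a finite set $A\subset\Z$ has algebra norm $\Omega(\log|A|)$. Green and Konyagin \cite{gk} raised the corresponding problem modulo a prime. Theorem \ref{thm.set} settles it up to a power of $\log\log|A|$.

\begin{corollary}\label{cor.prime}
Suppose that $p$ is prime and $A\subset\Z/p\Z$ has $16\leq|A|\leq p/2$. Then
\[
\|1_A\|_{A(\Z/p\Z)}=\Omega\left(\frac{\log|A|}{(\log\log|A|)^{O(1)}}\right).
\]
\end{corollary}

We prove this, and compare it with earlier work, in \S\ref{sec.rel}.

\subsection{Outline of the paper}

The broad plan is that of \cite{gs,san20}, where the role of quantitative continuity comes from \cite{gk}. A Freiman-type theorem finds an approximate group on which $f$ is not too sparse. A continuity result then finds a subgroup on whose cosets $f$ is nearly constant. One subtracts the rounded average of $f$ over that subgroup, and repeats. We depart from this plan in two ways.

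The first concerns continuity. Instead of shrinking a Bohr set in stages, we take a measure that solves a variational problem. The measures are introduced in \S\ref{sec.fm} and the problem in \S\ref{sec.st}. In \S\ref{sec.qc} we state the continuity result and prove the version needed for Theorem \ref{thm.int}. The version for sets takes two further sections: \S\ref{sec.const} gets constant accuracy, and \S\ref{sec.acc} amplifies it.

The second concerns the iteration. In \cite{gs,san20} the rounding errors double at each step, so exponential accuracy is needed. We always apply the continuity result to the original function, and show in \S\ref{sec.ie} that the errors then grow only quasi-polynomially. We also keep the remainder exactly integer-valued. This lets us use H\"older's inequality in place of arithmetic connectivity, and makes the Freiman-type theorem of \S\ref{sec.ft} cheap to apply. The parts are assembled in \S\ref{sec.main}.

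\subsection{Limitations of the argument}

The natural conjecture is that $\exp(O(M))$ cosets suffice for every integer-valued function, and we do not prove this. For sets we miss it by a power of $\log 2M$, which we have not tried to optimise. For general functions the correct exponent of $M$ is left between $1$ and $2$. The reason is that \S\ref{sec.const} uses the bound $\|f\|_\infty\leq 1$, and \S\ref{sec.acc} uses the fact that the exceptional values of $f$ all lie on one side of its local average. We also make no claims about almost integer-valued functions or infinite groups, both of which are treated in \cite{san20}.

\section{Ferromagnetic measures}\label{sec.fm}

We write $\|\cdot\|_p$ for the norm of $L_p(m_G)$, and $\tau_xf(y):=f(y-x)$. For a measure $\mu$ we put $\wh{\mu}(\gamma):=\int\overline{\gamma}\,d\mu$ and $f\ast\mu:=\int\tau_xf\,d\mu(x)$. We write $\|\mu\|$ for its total variation and $\mu^{(n)}$ for its $n$-fold convolution. All implied constants are absolute.

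A real function $u$ is \textbf{positive definite} if $\wh{u}\geq 0$. This property is preserved by sums, products, exponentiation and composition with homomorphisms. Given a probability measure $\mu$ and a real function $u$, let $\mu[u]$ be the probability measure whose density with respect to $\mu$ is proportional to $e^u$.

We call a probability measure on $G$ \textbf{ferromagnetic} if it is the image of $m_{G'}[\psi]$ under a homomorphism $G'\to G$, where $G'$ is a finite Abelian group and $\psi$ is positive definite on $G'$. If $\mu$ is ferromagnetic then $\wh{\mu}\geq0$, so $\mu$ is symmetric, and $\mu[u]$ is ferromagnetic for every positive definite $u$.

These measures will take the place of Bohr sets. Their main property is a correlation inequality of Ginibre \cite{gin}, as extended by Messager, Miracle-Sol\'e and Pfister \cite{mmp}. We include their proof, adapted to finite groups.

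\begin{lemma}[Comparison]\label{lem.comp}
Suppose that $\mu$ is ferromagnetic and $u,v$ are real functions with $|\wh{v}|\leq\wh{u}$. Then $|\wh{\mu[v]}|\leq\wh{\mu[u]}$.
\end{lemma}

\begin{proof}
Pulling back to $G'$ and adding $\psi$ to both functions, we may assume that $\mu=m_G$. It is enough to show that for all $\chi\in\wh{G}$ and $|\omega|=1$ we have
\[
\iint\left(\Re\chi(x)-\Re\omega\chi(x')\right)e^{u(x)+v(x')}\,dm_G(x)\,dm_G(x')\geq0.
\]
For suitable unimodular $\omega_\gamma$, the exponent is
\[
\sum_\gamma\sum_{\pm}\tfrac12\left(\wh{u}(\gamma)\pm|\wh{v}(\gamma)|\right)\left(\Re\gamma(x)\pm\Re\omega_\gamma\gamma(x')\right).
\]
The coefficients are non-negative. Expanding the exponential, we are reduced to showing that every integral
\begin{equation}\label{eq.gin}
\iint\prod_{j=1}^n\left(\Re\gamma_j(x)\pm\Re e^{2i\theta_j}\gamma_j(x')\right)dm_G(x)\,dm_G(x')
\end{equation}
is non-negative, whatever the characters, angles and signs.

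Let $K\leq(\R/2\pi\Z)^n$ be the image of $G$ under $x\mapsto(\arg\gamma_j(x))_j$, and let $K':=\{s:2s\in K\}$. The map $(s,t)\mapsto(s-t,s+t)$ is a surjective homomorphism from the finite group $\{(s,t)\in K'\times K':s-t\in K\}$ to $K\times K$. In these coordinates the $j$th factor in (\ref{eq.gin}) is
\[
2\cos(s_j+\theta_j)\cos(t_j+\theta_j)\quad\text{or}\quad 2\sin(s_j+\theta_j)\sin(t_j+\theta_j).
\]
The product thus has the form $F(s)F(t)$ with $F$ real. Hence (\ref{eq.gin}) is a positive multiple of $\sum_{V\in K'/K}(\sum_{s\in V}F(s))^2$.
\end{proof}

The next lemma is the analogue of adding frequencies to a Bohr set.

\begin{lemma}[Pinning]\label{lem.pin}
Suppose that $\mu$ is ferromagnetic, $J\geq1$, and $u=J\sum_{i=1}^n\Re\gamma_i$ for some $\gamma_1,\dots,\gamma_n\in\wh{G}$. Then
\[
\mu[u]\leq(6J)^n\mu\quad\text{and}\quad\sum_{i=1}^n\left(1-\wh{\mu[u]}(\gamma_i)\right)\leq\frac{n\log 6J}{J}.
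\]
\end{lemma}

\begin{proof}
The function $\theta\mapsto e^{J(\cos\theta-1)}$ has non-negative Fourier coefficients. By considering $|\theta|\leq1/J$ we see that its mean is at least $1/(6J)$. Since $\wh{\mu}\geq0$, it follows that $Z:=\int e^{u-nJ}d\mu\geq(6J)^{-n}$. This gives the first inequality because $u\leq nJ$. The second is Jensen's inequality applied to $\int e^{nJ-u}d\mu[u]=Z^{-1}$.
\end{proof}

\section{Stable measures}\label{sec.st}

From now on we fix $M\geq1$ and $f:G\to\Z$ with $\|f\|_{A(G)}\leq M$, and write
\[
w:=|\wh{f}|\quad\text{and}\quad\|a\|_w^2:=\sum_\gamma w(\gamma)|a(\gamma)|^2.
\]
Note that $w$ is even and $\|f\|_\infty\leq M$. We say that a probability measure $\mu$ is \textbf{$C$-stable} if, for all $K\geq1$ and all probability measures $\mu'\leq K\mu$, we have
\[
\|\wh{\mu'}-\wh{\mu}\|_w^2\leq C^{-1}\log K.
\]
We produce stable measures by maximising a mean-field free energy. The monotonicity below comes from the usual supermodularity argument, as in \cite{top}.

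\begin{lemma}[Stabilisation]\label{lem.stab}
Suppose that $C\geq1$. Then to each ferromagnetic $\mu$ we can assign a $C$-stable ferromagnetic $\mu^*$ in such a way that
\begin{enumerate}
\item $\mu^*\leq e^{2CM}\mu$ and $\wh{\mu^*}\geq\wh{\mu}$;
\item $\wh{\mu[v]^*}\geq\wh{\mu^*}$ for every positive definite $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a:\supp w\to\C$ with $a(-\gamma)=\overline{a(\gamma)}$, put
\[
u_a:=2C\sum_\gamma w(\gamma)a(\gamma)\gamma\quad\text{and}\quad F_\mu(a):=\log\int e^{u_a}d\mu-C\|a\|_w^2.
\]
The function $F_\mu$ is continuous and tends to $-\infty$ at infinity. Expanding the exponential and using $\wh{\mu}\geq0$ gives $F_\mu(a)\leq F_\mu(|a|)$. The non-negative maximisers of $F_\mu$ therefore form a non-empty compact set.

Write $\vee$ and $\wedge$ for pointwise maximum and minimum. If $a,b\geq0$ and $v$ is positive definite, then
\begin{equation}\label{eq.super}
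F_{\mu[v]}(a\vee b)-F_{\mu[v]}(b)\geq F_\mu(a)-F_\mu(a\wedge b).
\end{equation}
Indeed, the quadratic terms on the two sides agree. With $c:=a\vee b-b=a-a\wedge b$, the remaining terms are $\log\int e^{u_c}d\mu[v+u_b]$ and $\log\int e^{u_c}d\mu[u_{a\wedge b}]$. Since $e^{u_c}$ is positive definite, Lemma \ref{lem.comp} shows that the first is at least the second.

By (\ref{eq.super}) with $v=0$, the set of non-negative maximisers is closed under $\vee$, so it has a greatest element $a_\mu$. By (\ref{eq.super}) for general $v$ we have $a_{\mu[v]}\geq a_\mu$. Put $\mu^*:=\mu[u_{a_\mu}]$. Then (2) and the second half of (1) follow from Lemma \ref{lem.comp}.

Now let $\mu'\leq K\mu^*$ be a probability measure, and write $a:=a_\mu$ and $b:=\wh{\mu'}|_{\supp w}$. By Jensen's inequality,
\begin{align*}
0\geq F_\mu(b)-F_\mu(a)&=\log\int e^{u_b-u_a}d\mu^*-C\|b\|_w^2+C\|a\|_w^2\\
&\geq\int(u_b-u_a)\,d\mu'-\log K-C\|b\|_w^2+C\|a\|_w^2\\
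&=C\|b-a\|_w^2-\log K.
\end{align*}
Taking $\mu'=\mu^*$ and $K=1$ shows that $a=\wh{\mu^*}$ on $\supp w$, and stability follows. It also follows that $u_a\leq2CM$. Since $\int e^{u_a}d\mu\geq1$, we get $\mu^*\leq e^{2CM}\mu$.
\end{proof}

\section{Quantitative continuity}\label{sec.qc}

For the rest of the paper $\ell$ is an integer with $\ell\geq L_0\log2M$, where $L_0$ is a sufficiently large absolute constant. In particular $\ell$ is large and $M\leq e^{\ell/100}$; we use such consequences without comment. Put $\sigma:=1$ if $f$ is $\{0,1\}$-valued and $\sigma:=2$ otherwise.

We measure the invariance of a real function $\phi$ under a ferromagnetic $\mu$ by
\[
D_\mu(\phi):=\sum_\gamma|\wh{\phi}(\gamma)|^2(1-\wh{\mu}(\gamma))=\frac12\int\|\tau_x\phi-\phi\|_2^2\,d\mu(x).
\]
If $\|\phi\|_2\leq1$, then the triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq.inv}
\|\phi^2-\phi^2\ast\mu^{(n)}\|_1\leq3nD_\mu(\phi)^{1/2}.
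\end{equation}

\begin{proposition}\label{prop.qc}
Suppose that $\mu_0$ is ferromagnetic. Then there is a subgroup $H\leq G$ with
\[
\mu_0(H)\geq\exp(-O(M^\sigma\ell^{20})),
\]
and an $H$-invariant $k:G\to\Z$ with $\|k\|_\infty\leq2M$, such that
\[
\int_{\{f\neq k\}}\phi^2\,dm_G\leq e^{-\ell}
\]
whenever $\phi$ is real, $\|\phi\|_2=1$, and either $D_{\mu_0}(\phi)\leq e^{-\ell^2}$ or $\phi$ is a multiple of the indicator function of a coset of $H$.
\end{proposition}

To prove this we shall find a ferromagnetic $\mu$, and an integer-valued $k$ with $\|k\|_\infty\leq 2M$ and group of periods $H:=\{x:\tau_xk=k\}$, such that
\begin{enumerate}
\item[(a)] $\wh{\mu}\geq\wh{\mu_0}$ and $\mu\leq\exp(O(M^\sigma\ell^{20}))\mu_0$;
\item[(b)] $\mu(G\setminus H)\leq e^{-\ell^2}$;
\item[(c)] $\int_{\{f\neq k\}}\phi^2\,dm_G\leq e^{-\ell}$ for all real $\phi$ with $\|\phi\|_2=1$ and $D_\mu(\phi)\leq e^{-\ell^2}$.
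\end{enumerate}
This suffices, since $D_\mu\leq D_{\mu_0}$ by (a), and the normalised indicator function of a coset of $H$ has $D_\mu(\phi)=\mu(G\setminus H)$.

We shall use the following fact several times. It is proved by replacing the variables one at a time.

\begin{observation}
Suppose that $Y_1,\dots,Y_n$ are independent $G$-valued random variables, and that replacing any one of them by an independent copy changes $F(y+Y_1+\dots+Y_n)$ with probability at most $\epsilon$. Then this quantity differs from an independent copy of itself with probability at most $n\epsilon$. Hence it takes some one value with probability at least $1-n\epsilon$.
\end{observation}

Put $\epsilon:=e^{-\ell^3}$ and $N_0:=\lceil100M\rceil$. When a measure $\mu$ is under discussion, $X,X',X_i,X_i'$ denote independent random variables with law $\mu$.

\begin{lemma}[Exact periods]\label{lem.per}
Suppose that $\mu$ is ferromagnetic, $N\geq1$, and $k_0:G\to\Z$ has $\|f\ast\mu^{(N)}-k_0\|_\infty\leq\frac1{100}$ and
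\[
\P(k_0(y+X)\neq k_0(y+X'))\leq\epsilon\quad\text{for all }y\in G.
\]
Then there is $k:G\to\Z$ with $\|f\ast\mu^{(N+N_0)}-k\|_\infty\leq\frac1{50}$ whose group of periods satisfies \textup{(b)}.
\end{lemma}

\begin{proof}
Let $I:=\lfloor(400M\epsilon)^{-1}\rfloor$ and $F_i:=f\ast\mu^{(N+i)}$. For $i\leq I$, the Observation shows that $k_0(y+X_1+\dots+X_i)$ takes some value $k_i(y)$ with probability at least $1-i\epsilon$. Since $\|k_0\|_\infty\leq2M$, we get
\[
\|F_i-k_i\|_\infty\leq\tfrac1{100}+4Mi\epsilon\leq\tfrac1{50}.
\]
Since $0\leq\wh{\mu}\leq1$, for $i\geq N_0$ we also have
\[
\|F_i-F_{i+1}\|_\infty\leq M\max_{0\leq t\leq1}t^i(1-t)\leq M/i\leq\tfrac1{100}.
\]
Hence $k_{N_0}=\dots=k_I=:k$. If $x$ is not a period of $k$ then $\|\tau_xF_I-F_I\|_\infty\geq\frac12$. On the other hand,
\[
\E\|\tau_XF_I-F_I\|_\infty\leq\sum_\gamma w(\gamma)\wh{\mu}(\gamma)^I(2-2\wh{\mu}(\gamma))^{1/2}\leq MI^{-1/2}.
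\]
Thus $\mu(G\setminus H)\leq2MI^{-1/2}\leq e^{-\ell^2}$.
\end{proof}

The general case of the proposition is now short. The first step is a Hilbert space increment in the same spirit as those of \cite{bghjn,car}.

\begin{proof}[Proof of Proposition \ref{prop.qc} when $\sigma=2$]
Apply Lemma \ref{lem.stab} with $C:=M\ell^4$ and put $\mu:=\mu_0^*$, so that (a) holds. Fix $y\in G$ and a sign, and let $E$ be the set of $x$ with $\pm(f(y+x)-f\ast\mu(y))>\frac1{100}$. If $\mu(E)>0$, let $\mu'$ be $\mu$ conditioned on $E$. Fourier inversion, the Cauchy--Schwarz inequality and stability give
\[
\frac1{100}\leq\left|\int f(y+x)\,d(\mu'-\mu)(x)\right|\leq M^{1/2}\|\wh{\mu'}-\wh{\mu}\|_w\leq\ell^{-2}\left(\log\frac1{\mu(E)}\right)^{1/2}.
\]
Hence $\mu(E)\leq\epsilon/4$. It follows that there is an integer $k_0(y)$ within $\frac1{100}$ of $f\ast\mu(y)$, and that $\P(f(y+X)\neq k_0(y))\leq\epsilon/2$.

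Comparing both $k_0(y+X)$ and $k_0(y+X')$ with $f(y+X+X')$, we see that Lemma \ref{lem.per} applies with $N=1$. It gives $k$ and $H$ satisfying (b).

Put $n:=N_0+1$. By the Observation, $f(y+X_1+\dots+X_n)$ takes one value with probability at least $1-n\epsilon$. Its mean is within $\frac1{50}$ of $k(y)$, so that value is $k(y)$. Using (b), we get
\[
\|1_{\{f\neq k\}}\ast\mu^{(n)}\|_\infty\leq n(\epsilon+e^{-\ell^2}),
\]
and (c) follows from (\ref{eq.inv}).
\end{proof}

\section{Continuity for sets: constant accuracy}\label{sec.const}

In this section and the next, $f$ is $\{0,1\}$-valued. Our first aim is to show that a much weaker stability hypothesis still produces a subgroup.

\begin{proposition}\label{prop.const}
Suppose that $\mu$ is ferromagnetic and $\ell^{20}$-stable. Then there are $k:G\to\{0,1\}$ and $N_1\leq e^\ell$ such that $\|f\ast\mu^{(N_1)}-k\|_\infty\leq\frac1{50}$ and the group of periods of $k$ satisfies \textup{(b)}.
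\end{proposition}

We treat low and high frequencies separately. For the low frequencies we use a form of Landau's inequality: a bounded function with small second differences has small first differences.

\begin{lemma}[Low frequencies]\label{lem.low}
Suppose that $\mu$ is ferromagnetic and $C$-stable, $t\geq n\geq1$ are integers, and $y\in G$. Then
\[
\P\left(|f\ast\mu^{(t)}(y+X)-f\ast\mu^{(t)}(y+X')|>4/n\right)\leq4e^{-C/n^2}.
\]
\end{lemma}

\begin{proof}
The function $g:=f\ast\mu^{(t-n)}$ takes values in $[0,1]$ and has $|\wh{g}|\leq w$. Given a probability measure $\mu'\leq e^{C/n^2}\mu$, put
\[
a_j:=\int g(y+x)\,d\left(\mu'^{(j)}\ast\mu^{(n+1-j)}\right)(x)\quad\text{for }0\leq j\leq n+1.
\]
By Fourier inversion and stability,
\[
|a_{j+2}-2a_{j+1}+a_j|\leq\|\wh{\mu'}-\wh{\mu}\|_w^2\leq n^{-2}.
\]
Therefore $1\geq|a_{n+1}-a_0|\geq(n+1)|a_1-a_0|-\binom{n+1}{2}n^{-2}$, and so
\[
\left|\int f\ast\mu^{(t)}(y+x)\,d(\mu'-\mu)(x)\right|=|a_1-a_0|\leq\frac2n.
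\]
Consider the event that $f\ast\mu^{(t)}(y+X)$ exceeds its mean by more than $2/n$. If it had probability at least $e^{-C/n^2}$, conditioning on it would contradict the last display. The same goes for deviations below the mean, and the lemma follows.
\end{proof}

For the high frequencies we need a version of Chang's theorem in which the dependence on the threshold is linear. Sanders \cite{san07} proved a result of this type for functions of small algebra norm, using an idea of M\'ela \cite{mel}. The first half of the next proof follows that approach, with dissociativity taken relative to a measure as in \cite{san12}. The second half uses Lemma \ref{lem.comp} to avoid shrinking $\mu$ in every direction.

\begin{lemma}[High frequencies]\label{lem.high}
Suppose that $\mu$ is ferromagnetic, $\nu=\mu^{(N)}$ for some $N\geq1$, $h$ is real with $\|h\|_\infty\leq1$ and $\|h\|_{A(G)}\leq M$, and $b\in(0,1]$. Then there is a ferromagnetic $\mu'\leq(600N^2)^{13\ell/b}\mu$ such that
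\[
\wh{\mu'}(\gamma)\geq1-\frac{\log(13\ell/b)}{N}\quad\text{whenever}\quad\left|\int h\gamma\,d\nu\right|\geq b.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of such $\gamma$, and put $n_0:=\lfloor13\ell/b\rfloor$, so that $n_0>12\ell/b$. Starting from $R_0:=1$, choose $\gamma_1,\gamma_2,\ldots\in\Delta$ for as long as possible subject to
\[
\int\gamma_iR_{i-1}\,d\nu\leq\frac1{n_0}\int R_{i-1}\,d\nu,\quad\text{where }R_i:=R_{i-1}\left(1+\tfrac12\Re\gamma_i\right).
\]
Repetitions are allowed. The integrals here are non-negative because $\wh{\nu}\geq0$.

Suppose that we can make $n_0$ choices. Then $\int R_{n_0}d\nu\leq(1+1/(2n_0))^{n_0}\leq2$. Choose unimodular $\omega_i$ with $\omega_i\int h\gamma_i\,d\nu\geq b$, and put
\[
R^t:=\prod_{i=1}^{n_0}\left(1+\frac t2\Re\omega_i\gamma_i\right)\quad\text{and}\quad p(t):=\int hR^t\,d\nu.
\]
Then $p'(0)\geq n_0b/2>6\ell$. For complex $|t|\leq1$ and any character $\chi$, expanding the product and using $\wh{\nu}\geq0$ gives
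\[
\left|\int\chi R^t\,d\nu\right|\leq\int\chi R_{n_0}\,d\nu\leq\int R_{n_0}\,d\nu\leq2.
\]
Hence $|p|\leq2M$ on the unit disc. Also $|p|\leq2$ on $[-1,1]$, since $R^t\geq0$ there. The coefficients of $p$ have modulus at most $2M$, so on $[-\frac12,\frac12]$ its Taylor polynomial of degree $\ell$ is bounded by $2+2M2^{-\ell}\leq3$. Bernstein's inequality now gives $|p'(0)|\leq6\ell$, a contradiction.

The process therefore stops after some $n<n_0$ steps. Writing $R:=R_n$, we have
\begin{equation}\label{eq.stop}
\int\gamma R\,d\nu>\frac1{n_0}\int R\,d\nu\quad\text{for all }\gamma\in\Delta.
\end{equation}
Put $J:=100N^2$ and $\mu':=\mu[J\sum_{i\leq n}\Re\gamma_i]$. By Lemma \ref{lem.pin}, $\mu'$ obeys the required upper bound.

For $i\leq n$ and $j\leq N$, let $\zeta_{ij}$ be independent points of the unit circle, independent of the $X_j$, with density proportional to $e^{J\Re\zeta}$. Their common mean $\rho$ is real. As in the proof of Lemma \ref{lem.pin} we have $\rho\geq1-J^{-1}\log6J$, so $\rho^N\geq\frac12$. Define
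\[
Z_{ij}:=\zeta_{ij}\gamma_i(X_j),\qquad S:=\sum_{j\leq N}X_j,\qquad Y:=\prod_{i\leq n}\left(1+\frac1{2\rho^N}\Re\prod_{j\leq N}Z_{ij}\right).
\]
Then $Y\geq0$ and $\E(Y\mid X_1,\dots,X_N)=R(S)$. Conditionally on $Z=(Z_{ij})$, the $X_j$ are independent, and $X_j$ has law $\mu[J\sum_i\Re\overline{Z_{ij}}\gamma_i]$. Lemma \ref{lem.comp} therefore gives $|\E(\gamma(X_j)\mid Z)|\leq\wh{\mu'}(\gamma)$, and so
\[
\int\gamma R\,d\nu=\E\left(Y\prod_{j\leq N}\E(\gamma(X_j)\mid Z)\right)\leq\wh{\mu'}(\gamma)^N\int R\,d\nu.
\]
By (\ref{eq.stop}), every $\gamma\in\Delta$ has $\wh{\mu'}(\gamma)\geq n_0^{-1/N}\geq1-N^{-1}\log n_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.const}]
Put $n:=\ell^2$, $N:=\ell^5$ and $\nu:=\mu^{(N)}$. We first split $f$ into two parts. The Lagrange coefficients for extrapolating to $0$ from the nodes $1^2,2^2,\dots,\ell^2$ are
\[
\alpha_j:=\prod_{i\leq\ell,\,i\neq j}\frac{i^2}{i^2-j^2},\quad\text{and}\quad|\alpha_j|=\frac{2(\ell!)^2}{(\ell-j)!\,(\ell+j)!}\leq2.
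\]
For $\lambda\geq0$, the remainder formula applied to $s\mapsto e^{-\lambda ns}$ gives
\begin{equation}\label{eq.lag}
\left|1-\sum_{j\leq\ell}\alpha_je^{-\lambda nj^2}\right|\leq(\lambda n)^\ell\,\ell!\leq(\lambda\ell^3)^\ell.
\end{equation}
Define
\[
v:=\sum_{j\leq\ell}\alpha_jf\ast\mu^{(nj^2)},\qquad h:=f-v,\qquad\Lambda:=\left\{\gamma:\wh{\mu}(\gamma)\geq1-\frac1{10\ell^3}\right\}.
\]
Then $\|h\|_\infty\leq3\ell$ and $|\wh{h}|\leq3\ell w$. By (\ref{eq.lag}) with $\lambda=-\log\wh{\mu}(\gamma)$, we also have $|\wh{h}|\leq5^{-\ell}w$ on $\Lambda$.

Fix $y\in G$ and put $h_y(x):=h(y+x)/(3\ell)$. For $b\in[2^{-\ell},1]$, let $\Delta_b$ be the set of $\gamma\notin\Lambda$ with $|\int h_y\gamma\,d\nu|\geq b$. The measure $\mu'$ provided by Lemma \ref{lem.high} has $\wh{\mu'}\geq1-\ell^{-4}$ on $\Delta_b$, so $\wh{\mu'}-\wh{\mu}\geq1/(20\ell^3)$ there. By stability,
\[
\sum_{\gamma\in\Delta_b}w(\gamma)\leq400\ell^6\cdot\ell^{-20}\cdot\frac{13\ell}{b}\log(600N^2)=O(\ell^{-12}b^{-1}).
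\]
It follows that
\begin{align*}
\int h_y^2\,d\nu&=\sum_\gamma\wh{h_y}(\gamma)\int h_y\gamma\,d\nu\\
&\leq5^{-\ell}M+2^{-\ell}M+\int_{2^{-\ell}}^1\sum_{\gamma\in\Delta_b}w(\gamma)\,db=O(\ell^{-11}).
\end{align*}

Now consider the points
\[
T_i:=y+X_1'+\dots+X_i'+X_{i+1}+\dots+X_N\quad\text{for }0\leq i\leq N.
\]
Each $T_i-y$ has law $\nu$, so $\E h(T_i)^2=O(\ell^{-9})$. With probability $1-O(\ell^{-4})$, then, we have $|h(T_i)|<\frac14$ for all $i$. By Lemma \ref{lem.low}, with probability at least $1-4N\ell e^{-\ell^{16}}$ we have $|v(T_i)-v(T_{i-1})|\leq8\ell/n<\frac12$ for all $i$. When both events occur, the integers $f(T_i)$ are all equal.

Since $T_0$ and $T_N$ are independent, we conclude that
\[
2f\ast\nu(y)\left(1-f\ast\nu(y)\right)=\P(f(T_0)\neq f(T_N))=O(\ell^{-4}).
\]
Thus $f\ast\nu$ is uniformly within $\frac1{100}$ of an integer-valued function $k_0$. Lemma \ref{lem.low} with $t=N$ shows that $k_0$ satisfies the other hypothesis of Lemma \ref{lem.per}. That lemma gives the result with $N_1:=N+N_0$.
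\end{proof}

\section{Continuity for sets: high accuracy}\label{sec.acc}

It remains to arrange (c). If (c) fails then $f$ or $1-f$ is locally the indicator function of a sparse set, and such a function has a large third moment. We shall deduce that $w$ has substantial overlap with one of its translates. Pinning the corresponding character merges parts of the spectrum, and this cannot happen often. The idea that pinning a character merges Fourier mass of a Boolean function is used over $\F_2^n$ by Shpilka, Tal and Volk \cite{stv} and by Tsang, Wong, Xie and Zhang \cite{twxz}.

Put $\theta:=e^{-3\ell}$. For ferromagnetic $\mu$ define
\begin{gather*}
d_\mu(\gamma):=\|1-\gamma\|_{L_2(\mu)}=(2-2\wh{\mu}(\gamma))^{1/2},\\
U_\mu(\gamma):=\theta+\sum_\chi w(\chi)\left(1-\frac{d_\mu(\gamma-\chi)}{\theta}\right)_+,\qquad
\Phi(\mu):=\sum_\gamma w(\gamma)\log\frac{U_\mu(\gamma)}{\theta}.
\end{gather*}
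The functions $d_\mu$ and $U_\mu$ are even, $d_\mu$ is sub-additive, and $0\leq\Phi(\mu)\leq4M\ell$.

\begin{lemma}\label{lem.merge}
Suppose that $\mu$ and $k$ are as in Proposition \ref{prop.const} and that \textup{(c)} fails. Then, writing $d=d_\mu$ and $U=U_\mu$, there is $\xi\in\wh{G}$ with $d(\xi)\geq2\theta$ and
\begin{equation}\label{eq.merge}
\sum_{\gamma:\,U(\gamma+\xi)\geq4\theta}w(\gamma)\frac{U(\gamma+\xi)}{U(\gamma)+U(\gamma+\xi)}\geq\frac14.
\end{equation}
\end{lemma}

\begin{proof}
Take a function for which (c) fails and multiply it by $k$ or by $1-k$. In view of (b), one of these choices gives a real $\phi_0$ such that $k$ is constant on its support and
\[
\|\phi_0\|_2\leq1,\qquad D_\mu(\phi_0)\leq3e^{-\ell^2},\qquad\alpha:=\int_{\{f\neq k\}}\phi_0^2\,dm_G\geq\tfrac12e^{-\ell}.
\]
Let $T$ be whichever of $f$ and $1-f$ agrees with $1_{\{f\neq k\}}$ on $\supp\phi_0$. Put $F:=T\ast\mu^{(N_1)}$ and $h:=T-F$. Then $\|h\|_\infty\leq1$ and
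\begin{equation}\label{eq.hhat}
|\wh{h}(\gamma)|\leq w(\gamma)\min\left\{1,\tfrac12N_1d(\gamma)^2\right\}.
\end{equation}
On $\supp\phi_0$ we have $0\leq F\leq\frac1{50}$, so there
\[
h^3\geq\left(\tfrac{49}{50}\right)^3T-\tfrac1{2500}F\quad\text{and}\quad h^2\leq T+\tfrac1{50}F.
\]
Moreover $\int T\phi_0^2\,dm_G=\alpha$, and hence $\int F\phi_0^2\,dm_G\leq2\alpha$ by (\ref{eq.inv}).

Let $s:=e^{-\ell^2/4}$ and $\phi:=\sum_{d(\chi)\leq s}\wh{\phi_0}(\chi)\chi$. This function is real, and $\|\phi-\phi_0\|_2^2\leq2D_\mu(\phi_0)s^{-2}\leq6s^2$. We therefore have
\begin{equation}\label{eq.mom}
\int h^3\phi^2\,dm_G\geq0.93\alpha\quad\text{and}\quad\|h\phi\|_2^2\leq1.05\alpha.
\end{equation}

Write $c:=\wh{h\phi}$ and $\Omega:=\{\xi:d(\xi)\geq2\theta,\ U(\xi)\geq4\theta\}$. If $\xi\notin\Omega$ then
\[
\sum_{\gamma:\,d(\xi-\gamma)\leq s}|\wh{h}(\gamma)|\leq6\theta.
\]
Indeed, when $U(\xi)<4\theta$ this follows from the definition of $U$, and when $d(\xi)<2\theta$ the sum is at most $5MN_1\theta^2$ by (\ref{eq.hhat}). Since $c(\xi)=\sum_\gamma\wh{h}(\gamma)\wh{\phi}(\xi-\gamma)$, the Cauchy--Schwarz inequality gives
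\begin{equation}\label{eq.off}
\sum_{\xi\notin\Omega}|c(\xi)|^2\leq6\theta\sum_{\xi,\gamma}|\wh{h}(\gamma)||\wh{\phi}(\xi-\gamma)|^2\leq6\theta M.
\end{equation}

We now expand the third moment:
\[
\int h^3\phi^2\,dm_G=\sum_{\gamma_1+\gamma_2+\gamma_3+\chi_1+\chi_2=0}\wh{h}(\gamma_1)\wh{h}(\gamma_2)\wh{h}(\gamma_3)\wh{\phi}(\chi_1)\wh{\phi}(\chi_2).
\]
The moduli of the terms sum to at most $M^3$. By symmetry in $\gamma_1,\gamma_2,\gamma_3$, the sum is unchanged if we insert the weight $3\psi(\gamma_1,\gamma_2,\gamma_3)$, where
\[
\psi(\gamma_1,\gamma_2,\gamma_3):=\frac{U(\gamma_3)^{-1}}{U(\gamma_1)^{-1}+U(\gamma_2)^{-1}+U(\gamma_3)^{-1}}.
\]
Translating by a character $\chi$ with $d(\chi)\leq s$ changes $U$ by at most $Ms/\theta$, and $U\geq\theta$. We may therefore replace the weight by $3\psi(\gamma_1+\chi_1,\gamma_2+\chi_2,\gamma_3)$ at a total cost of $O(M^4s\theta^{-2})$. The sum then becomes
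\[
3\sum_{\xi_1+\xi_2+\gamma=0}\psi(\xi_1,\xi_2,\gamma)c(\xi_1)c(\xi_2)\wh{h}(\gamma).
\]
By (\ref{eq.mom}), (\ref{eq.off}) and Cauchy--Schwarz, the terms with $\xi_1\notin\Omega$ or $\xi_2\notin\Omega$ contribute $O(M^{3/2}\theta^{1/2}\alpha^{1/2})$. Both errors are less than $\alpha/100$.

In the remaining terms we use $2|c(\xi_1)c(\xi_2)|\leq|c(\xi_1)|^2+|c(\xi_2)|^2$, the symmetry of $\psi$ in its first two arguments, and the bound $\psi(\xi_1,\xi_2,\gamma)\leq U(\xi_2)/(U(\gamma)+U(\xi_2))$. This yields
\[
0.9\alpha\leq3\sum_{\xi\in\Omega}|c(\xi)|^2\sum_{\gamma:\,\gamma+\xi\in\Omega}w(\gamma)\frac{U(\gamma+\xi)}{U(\gamma)+U(\gamma+\xi)}.
\]
Since $\sum_\xi|c(\xi)|^2\leq1.05\alpha$, some $\xi\in\Omega$ satisfies (\ref{eq.merge}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.qc} when $\sigma=1$]
We use Lemma \ref{lem.stab} with $C:=\ell^{20}$, and put $J:=e^{20\ell}$. Starting from $\mu_0$, we define ferromagnetic measures $\mu_i$ as follows. Apply Proposition \ref{prop.const} to $\mu:=\mu_i^*$, obtaining $k$ and $H$ that satisfy (b). If (c) holds, stop. Otherwise take $\xi$ from Lemma \ref{lem.merge} and put $\mu_{i+1}:=\mu_i[J\Re\xi]$.

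We show that each step increases $\Phi$. Write $d,U$ for the functions associated with $\mu_i^*$, and $d',U'$ for those associated with $\mu_{i+1}^*$. By Lemma \ref{lem.stab}(2) we have $d'\leq d$, and so $U'\geq U$. By Lemma \ref{lem.stab}(1) and Lemma \ref{lem.pin} we have $d'(\xi)\leq\theta^3$. Hence
\[
d'(\gamma-\chi)\leq\min\left\{d(\gamma-\chi),\ d(\gamma+\xi-\chi)+\theta^3\right\}.
\]
Since $d(\xi)\geq2\theta$, at most one of $d(\gamma-\chi)$ and $d(\gamma+\xi-\chi)$ is less than $\theta$. Summing over $\chi$, we get
\[
U'(\gamma)\geq U(\gamma)+U(\gamma+\xi)-\theta-M\theta^2.
\]
This is at least $U(\gamma)+\frac12U(\gamma+\xi)$ when $U(\gamma+\xi)\geq4\theta$. Since $\log(1+t/2)\geq t/(2+2t)$ for $t\geq0$, it follows from (\ref{eq.merge}) that $\Phi(\mu_{i+1}^*)\geq\Phi(\mu_i^*)+\frac18$.

The process thus stops at some $i\leq32M\ell$. At that point (b) and (c) hold. So does (a), because $\wh{\mu_i^*}\geq\wh{\mu_i}\geq\wh{\mu_0}$ and
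\[
\mu_i^*\leq e^{2M\ell^{20}}(6J)^{32M\ell}\mu_0.\qedhere
\]
\end{proof}

\section{A Freiman-type theorem}\label{sec.ft}

The initial measure in Proposition \ref{prop.qc} will come from the following result.

\begin{proposition}\label{prop.fr}
Suppose that $K\geq1$. Then there is $1\leq q=O(\log^{O(1)}2K)$ with the following property. If $A\subset G$ is non-empty and $\|1_A\ast1_A\|_2^2\geq m_G(A)^3/K$, then there are a set $P$ and a real function $\phi$ with $\|\phi\|_2=1$ such that
\[
|P|\geq e^{-q}|A|,\qquad|A\cap P|\geq e^{-q}|P|,\qquad\phi^2\geq e^{-q}m_G(P)^{-1}1_P.
\]
Moreover, for every $t\in(0,1]$ there is a ferromagnetic $\mu_0$ with
\[
D_{\mu_0}(\phi)\leq t\quad\text{and}\quad\mu_0(\{x\})\leq\frac{(2/t)^q}{|A|}\text{ for all }x\in G.
\]
\end{proposition}

\begin{proof}
By the Balog--Szemer\'edi--Gowers theorem \cite[Chapter 2]{tv}, there are $K'=(2K)^{O(1)}$ and $A'\subset A$ with $|A'|\geq|A|/K'$ and $|A'+A'|\leq K'|A'|$. By Sanders's Bogolyubov--Ruzsa lemma \cite[Theorem 1.1]{san12}, $2A'-2A'$ contains a proper coset progression of dimension $O(\log^{O(1)}2K')$ and size at least $\exp(-O(\log^{O(1)}2K'))|A'|$. That is, it contains a translate of a set of this size of the form
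\[
P_0=\left\{h+n_1x_1+\dots+n_dx_d:h\in H_0,\ 0\leq n_i<N_i\right\},
\]
where $H_0\leq G$, $1\leq d=O(\log^{O(1)}2K')$, and the listed sums are all distinct. The Pl\"unnecke--Ruzsa inequality \cite[Chapter 6]{tv} gives $|A'-P_0|\leq|3A'-2A'|\leq K'^5|A'|$. By averaging, some translate $P=y+P_0$ has $|A\cap P|\geq K'^{-5}|P|$.

Let $B:=\Z/2|G|\Z$, and write $|n|$ for the distance from $n\in B$ to $0$. The function $|G|-|n|$ is positive definite, since it equals $|I\cap(I+n)|$ for an interval $I$ of length $|G|$. For $s\in(0,1]$, take the probability measure on $H_0\times B^d$ with density proportional to $\exp(-\sum_i|n_i|/(sN_i))$. Let $\beta_s$ be its image under $(h,n)\mapsto h+\sum_in_ix_i$. Then $\beta_s$ is ferromagnetic. Define $\phi\geq0$ by $\phi^2m_G=\tau_y\beta_1$.

For $0<\lambda\leq|G|$ we have $\lambda/e\leq\sum_{n\in B}e^{-|n|/\lambda}\leq1+2\lambda$. The upper bound shows that $\beta_1\geq9^{-d}m_{P_0}$, which gives the required lower bound on $\phi^2$.

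Next, tile $\Z^d$ by the boxes $\prod_i[j_iN_i,(j_i+1)N_i)$ for $j\in\Z^d$. By properness, each $x\in G$ has at most one representation $h+\sum_in_ix_i$ with $n$ in a given box. On that box $|n_i|/N_i\geq|j_i|-1$. Hence
\[
\beta_s(\{x\})\leq\frac{(e/s)^d}{|P_0|}\left(\sum_{j\in\Z}e^{1-|j|}\right)^d\leq\frac{(17/s)^d}{|P_0|}.
\]

Finally, if $x=h+\sum_in_ix_i$ then $\tau_x\beta_1\geq\exp(-\sum_i|n_i|/N_i)\beta_1$, and so
\[
1-\int\phi\,\tau_x\phi\,dm_G\leq\sum_i\frac{|n_i|}{2N_i}.
\]
Under the weights $e^{-|n|/\lambda}$, the mean of $|n|$ on $B$ is at most the corresponding mean on $\Z$, which is $1/\sinh(1/\lambda)\leq\lambda$. Thus $D_{\beta_s}(\phi)\leq ds/2$. The result follows with $\mu_0:=\beta_{t/d}$.
\end{proof}

\section{Inclusion--exclusion}\label{sec.ie}

Call a subgroup $H$ \textbf{regular} if, on each coset of $H$, the function $f$ takes a single value at all but a proportion $e^{-\ell}$ of the points. Put
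\[
\eta:=12M^2e^{-\ell}\quad\text{and}\quad Q:=(8M)^{\log_2M+2},
\]
and assume from now on that $Q\eta\leq\frac18$.

Given regular subgroups $H_1,H_2,\dots$, write $H_I:=\sum_{i\in I}H_i$, with $H_\emptyset=\{0\}$. If $|I|\leq3M$, the Observation shows that $f$ takes a single value on all but a proportion $6Me^{-\ell}$ of each coset of $H_I$. So $f\ast m_{H_I}$ is uniformly within $\eta$ of an integer-valued function, which we denote by $(f\ast m_{H_I})_\Z$. Define
\begin{equation}\label{eq.fg}
f_r:=\sum_{I\subset[r]}(-1)^{|I|}f\ast m_{H_I}\quad\text{and}\quad g_r:=\sum_{I\subset[r]}(-1)^{|I|}(f\ast m_{H_I})_\Z,
\end{equation}
where $[r]=\{1,\dots,r\}$. The trivial bound on $\|f_r-g_r\|_\infty$ is $2^r\eta$, which is too weak for us. We shall instead show that $g_r$ has a much shorter formula. Quasi-polynomial inclusion--exclusion formulae for set systems with few Venn regions appear in \cite{gmpst}; here the algebra norm takes the place of the number of regions.

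\begin{lemma}\label{lem.ie}
Suppose that $r\leq2M$ and $H_1,\dots,H_r$ are regular. Then there is a real measure $\kappa$ with $\|\kappa\|\leq Q$ and $\|g_r-f\ast\kappa\|_\infty\leq Q\eta$. Moreover, for every regular $H$ we have
\begin{equation}\label{eq.ie}
\left\|g_r\ast m_H-\sum_{I\subset[r]}(-1)^{|I|}(f\ast m_{H_I+H})_\Z\right\|_\infty\leq2Q\eta.
\end{equation}
\end{lemma}

\begin{proof}
Put $H_{r+1}:=H$, and work in the ring $\Z[e_1,\dots,e_{r+1}]/(e_i^2-e_i)$, which has basis $e_I:=\prod_{i\in I}e_i$. For $a=\sum_Ia_Ie_I$ write
\[
\|a\|:=\sum_I|a_I|,\qquad\kappa_a:=\sum_Ia_Im_{H_I},\qquad\rho(a):=\sum_Ia_I(f\ast m_{H_I})_\Z.
\]
Then $a\mapsto\kappa_a$ is a ring homomorphism, $\rho$ is additive, and
\begin{equation}\label{eq.round}
\|\rho(a)-f\ast\kappa_a\|_\infty\leq\eta\|a\|.
\end{equation}
Call $\|f\ast\kappa_a\|_{A(G)}$ the \emph{mass} of $a$. Since $\wh{m_{H_j}}$ is $\{0,1\}$-valued, the masses of $ae_j$ and $a(1-e_j)$ add up to the mass of $a$.

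Let $\mathcal{N}$ be the ideal generated by those $b$ that have $\|b\|\leq4M$ and mass less than $\frac12$. For such $b$ and any $I$, (\ref{eq.round}) gives $\|\rho(be_I)\|_\infty<\frac12+4M\eta<1$, so $\rho(be_I)=0$. Hence $\rho$ vanishes on $\mathcal{N}$. Put $T:=\lfloor\log_2M\rfloor+2$.

\begin{claim}
Suppose that $b$ is a product of $t\leq T$ factors of the form $e_i$ or $1-e_i$ with $i\leq r$, that $b$ has mass at most $2^{-t}M$, and that $J\subset[r]$. Then $b\prod_{j\in J}(1-e_j)$ is congruent modulo $\mathcal{N}$ to an element of norm at most $2^T(r+1)^{T-t}$.
\end{claim}

We use downward induction on $t$. If $t=T$ then $b\in\mathcal{N}$, so suppose that $t<T$. If $be_j$ has mass more than $2^{-t-1}M$ for some $j\in J$, then we apply the inductive hypothesis to $b(1-e_j)$; this does not change the product. Otherwise we use the identity
\[
b\prod_{j\in J}(1-e_j)=b-\sum_{j\in J}be_j\prod_{i\in J,\,i<j}(1-e_i)
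\]
and apply the inductive hypothesis to each $be_j$. The resulting element has norm at most $2^t+r2^T(r+1)^{T-t-1}\leq2^T(r+1)^{T-t}$. The claim is proved.

Taking $b=1$, we see that $\pi:=\prod_{j\leq r}(1-e_j)$ is congruent to some $a$ with $\|a\|\leq(2r+2)^T\leq Q$. The construction of $a$ does not involve $H$. Put $\kappa:=\kappa_a$. Then $g_r=\rho(\pi)=\rho(a)$, and the sum in (\ref{eq.ie}) is $\rho(\pi e_{r+1})=\rho(ae_{r+1})$. Both conclusions now follow from (\ref{eq.round}).
\end{proof}

\section{The main argument}\label{sec.main}

Theorems \ref{thm.int} and \ref{thm.set} are the two cases of the next result, which also bounds the number of subgroups.

\begin{theorem}\label{thm.main}
Suppose that $M\geq1$ and $f:G\to\Z$ has $\|f\|_{A(G)}\leq M$. Put $\sigma=1$ if $f$ is $\{0,1\}$-valued and $\sigma=2$ otherwise. Then there are $r\leq2M$, subgroups $H_1,\dots,H_r\leq G$, and functions $z_i:G/H_i\to\Z$ such that
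\[
f=\sum_{i=1}^r\sum_{W\in G/H_i}z_i(W)1_W\quad\text{and}\quad\|z_i\|_{\ell_1(G/H_i)}\leq\exp\left(O(M^\sigma\log^{O(1)}2M)\right).
\]
\end{theorem}

\begin{proof}
Let $q$ be given by Proposition \ref{prop.fr} for $K:=64Q^2M^4$. Put $\ell:=\lceil L_1(q+\log Q)\rceil$ for a sufficiently large absolute constant $L_1$. Then $\ell=O(\log^{O(1)}2M)$, and our standing assumptions on $\ell$ hold.

We construct regular subgroups $H_1,H_2,\dots$ such that, in the notation of (\ref{eq.fg}),
\begin{enumerate}
\item $\|f_r\|_{A(G)}\leq M-r/2$;
\item for $1\leq i\leq r$ we have $g_{i-1}-g_i=\sum_{W\in G/H_i}z_i(W)1_W$, where $z_i$ is integer-valued and $\|z_i\|_{\ell_1(G/H_i)}\leq\exp(O(M^\sigma\ell^{20}))$.
\end{enumerate}
We start with $f_0=g_0=f$ and stop when $g_r=0$. Since (1) forces $r\leq2M$, it is enough to show that we can continue whenever $g:=g_r$ is not identically zero.

Put $A:=\supp g$ and $\alpha:=m_G(A)$, and take $\kappa$ from Lemma \ref{lem.ie}. Then $\|g\|_\infty\leq2QM$. When $H=H_i$ for some $i\leq r$, the sum in (\ref{eq.ie}) vanishes, so $\|g\ast m_{H_i}\|_\infty\leq2Q\eta$.

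Let $S\subset\wh{G}$ be the union of the annihilators of $H_1,\dots,H_r$. Every term with $I\neq\emptyset$ in (\ref{eq.fg}) has Fourier transform supported in $S$. Hence $\wh{f_r}=\wh{f}=\wh{g}$ off $S$, while $\wh{f_r}=0$ on $S$. By Parseval's theorem,
\begin{equation}\label{eq.l2}
\|g-f_r\|_2^2\leq\sum_{i\leq r}\|g\ast m_{H_i}\|_2^2\leq2M\cdot2Q\eta\cdot\|g\|_1\leq e^{-\ell/2}\alpha.
\end{equation}

We deduce that $A$ has large additive energy. Put $s:=\sgn g$. By (\ref{eq.l2}) and H\"older's inequality,
\[
\frac\alpha2\leq\int f_rs\,dm_G\leq\|\wh{f_r}\|_{\ell_1}^{1/2}\|\wh{f_r}\|_{\ell_2}^{1/2}\|\wh{s}\|_{\ell_4}\leq M^{1/2}(2QM\alpha^{1/2})^{1/2}\|\wh{s}\|_{\ell_4}.
\]
Therefore $\|1_A\ast1_A\|_2^2\geq\|s\ast s\|_2^2\geq\alpha^3/K$.

Apply Proposition \ref{prop.fr} with $t:=e^{-\ell^2}$ to get $P$, $\phi$ and $\mu_0$. Then apply Proposition \ref{prop.qc} to the original function $f$ and the measure $\mu_0$, to get $H$ and $k$. The subgroup $H$ is regular. Comparing the lower bound on $\mu_0(H)$ with the upper bound on the point masses of $\mu_0$, and using $q\leq\ell$, we get
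\begin{equation}\label{eq.size}
|H|\geq\exp(-O(M^\sigma\ell^{20}))|A|.
\end{equation}
Put $H_{r+1}:=H$.

To check (1), note that $\|f\ast m_H-k\|_\infty\leq3Me^{-\ell}$. Every translate of $\phi$ is admissible in Proposition \ref{prop.qc}. Hence every translate $P'$ of $P$ has $m_{P'}(\{f\neq k\})\leq e^{q-\ell}$, and so
\[
\int|f-f\ast m_H|\,dm_{P'}\leq6Me^{q-\ell}.
\]
Convolving with $\kappa$, we obtain
\[
\int|g-g\ast m_H|\,dm_P\leq6QMe^{q-\ell}+2Q\eta.
\]
By (\ref{eq.l2}) and Cauchy--Schwarz we also have
\[
\int|(g-f_r)\ast m_H|\,dm_P\leq\left(\frac{e^{-\ell/2}\alpha}{m_G(P)}\right)^{1/2}\leq e^{q/2-\ell/4}.
\]
Together these give $\int|g-f_r\ast m_H|\,dm_P<\frac12e^{-q}$. But $|g|\geq1$ on $A$ and $m_P(A)\geq e^{-q}$, so $|f_r\ast m_H(x)|\geq\frac12$ for some $x$. Since $f_{r+1}=f_r-f_r\ast m_H$, it follows that
\[
\|f_{r+1}\|_{A(G)}=\|f_r\|_{A(G)}-\|f_r\ast m_H\|_{A(G)}\leq\|f_r\|_{A(G)}-\tfrac12.
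\]

To check (2), note that $g_r-g_{r+1}$ is the sum in (\ref{eq.ie}). It is integer-valued and $H$-invariant, so it defines a function $z_{r+1}:G/H\to\Z$. It is also uniformly within $\frac12$ of $g\ast m_H$, whence $|g_r-g_{r+1}|\leq2|g\ast m_H|$ pointwise. Thus
\[
\|z_{r+1}\|_{\ell_1(G/H)}\leq\frac2{|H|}\sum_{x\in G}|g(x)|\leq\frac{4QM|A|}{|H|},
\]
and (\ref{eq.size}) completes the proof.
\end{proof}

\section{Specific classes of groups}\label{sec.rel}

\subsection{Groups of exponent two}

For $G=\F_2^n$, Sanders \cite{san18} obtained the bound $\exp(M^{3+o(1)})$. Theorems \ref{thm.int} and \ref{thm.set} improve on this as well. The lower bound from arithmetic progressions is not available in these groups, and we make no claim of sharpness for them.

\subsection{Cyclic groups of prime order}

For subsets of $\Z/p\Z$ with density bounded away from $0$ and $1$, Green and Konyagin \cite{gk} proved that the algebra norm is at least $(\log p)^{1/3-o(1)}$, and Sanders \cite{san07} raised the exponent to $1/2-o(1)$. Konyagin and Shkredov obtained the sharp bound $\Omega(\log|A|)$ when $|A|\leq\exp((\log p/\log\log p)^{1/3})$; see \cite[\S11.2]{san20} for this and for results on sets of intermediate size. Corollary \ref{cor.prime} gives the exponent $1-o(1)$ throughout the range.

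\begin{proof}[Proof of Corollary \ref{cor.prime}]
Put $G:=\Z/p\Z$ and $M:=\|1_A\|_{A(G)}\geq1$, and take $z$ from Theorem \ref{thm.set}. The only cosets in $G$ are the singletons and $G$ itself. If $z(G)=0$ then $z$ is non-zero on every singleton in $A$. Otherwise it is non-zero on every singleton outside $A$. Since $|A|\leq p/2$, in both cases $\|z\|_{\ell_1(\mathcal{W}(G))}\geq|A|$. Hence $\log|A|=O(M\log^{O(1)}2M)$. Either $M\geq\log|A|$ or $\log2M=O(\log\log|A|)$, and the result follows.
\end{proof}

\end{document}
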